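\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\cB}{\mathcal B}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\mA}{\mathbb A}
\newcommand{\mP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}

\begin{document}
\title{Paving Springer fibers in characteristic different from two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $G$ be a connected reductive group over an algebraically closed field $k$ of characteristic $p\ge0$. Write $\g$ for its Lie algebra and $\cB$ for the variety of its Borel subgroups. The Springer fiber $\cB_N$ of a nilpotent $N\in\g$ consists of the Borel subgroups whose Lie algebra contains $N$. For $g\in G$ let $\cB^g$ be the fixed locus of $g$. If $s$ is semisimple and $\Ad(s)N=cN$ with $c\in k^*$, put $\cB_N^s=\cB_N\cap\cB^s$. All varieties carry their reduced structure.

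A variety is \emph{paved} if it has a finite filtration by closed subvarieties whose successive differences are affine spaces. The question whether Springer fibers are paved goes back to Spaltenstein, who treated types $A_n$ and $E_6$ \cite{Sp1,Sp2}, and to De Concini, Lusztig and Procesi, who treated the complex classical groups \cite{DLP}. For classical groups in good characteristic see \cite[Chapter 11]{Ja}. De Concini and Maffei \cite{DM} settled $E_7$ over $\mathbb C$, and with it all complex groups without a factor $E_8$. We prove the following.

\begin{theorem}\label{main}
Let $G$ be any connected reductive group and assume $p\ne2$. Then all the varieties $\cB_N$ and $\cB^s_N$, and the varieties $\cB^g$ for all $g\in G$, are paved.
\end{theorem}

The main point is that the theorem includes the bad primes: $p=3$ for all exceptional groups and $p=5$ for $E_8$. We know of no earlier paving theorem for $E_7$ or $E_8$ in bad characteristic. At these primes there is no Springer isomorphism between the unipotent and nilpotent varieties. Orbit maps can be inseparable, so the smoothness on which the reductions of \cite{DLP} rest is lost. There are also orbits with no complex counterpart. Finally, \cite{DM} uses the rationality of unirational surfaces, which fails in positive characteristic. We do not know whether the theorem holds for $p=2$. The exotic Springer fibers of type $F_4$ in that characteristic have been paved by Antor \cite{An}.

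\medskip

As in \cite{DLP}, we cut a Springer fiber by the orbits of a parabolic subgroup, and reduce to subvarieties $X_U$ of smaller flag varieties. Three ideas make this work. First, although $\ad N$ need not be surjective in the required degrees, it is surjective modulo each of the relevant Borel subalgebras, apart from two cases. We prove this by degenerating $N$. Secondly, in those two cases, which produce the new orbits, the failure is confined to some projective lines. Thirdly, we pave the $X_U$ for all exceptional groups by linear algebra and explicit blow ups, without using the results over $\mathbb C$.

\medskip

Solving equations one degree at a time, as we do below, is the method of \cite{DLP} and \cite{GKM}. Its variant with a linear obstruction resembles the treatment of quiver Grassmannians in \cite{CEFR}. Blow ups were used to repair decompositions by Schubert cells in \cite{DM}.

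\section{Recollections}

\subsection{Pavings}
An \emph{affine bundle} will mean a tower of torsors under vector bundles, and a $\mP^1$-bundle will mean the projectivization of a vector bundle of rank two. We use the following facts freely.

\begin{itemize}
\item[(P1)] Affine bundles and $\mP^1$-bundles over a paved variety are paved, by the Quillen--Suslin theorem. So are its open and closed subsets.
\item[(P2)] Let $\Gm$ act on a smooth quasi-projective variety so that all limits at $0$ exist. If the fixed locus is paved, so is the variety \cite{BB}.
\item[(P3)] Let $Y'$ be a smooth divisor in a smooth variety $Y$, both paved. The blow up of a line bundle on $Y$ along the zero section over $Y'$ is paved. Indeed, the proper transform of the part over $Y'$ is a line bundle on $Y'$, and its complement is a line bundle on $Y$.
\end{itemize}
Finitely many points of $\mA^2$ can be moved onto a line by an automorphism. So (P3) also paves the blow up of distinct points in $\mA^2$, in $\mP^2$, or in a $\mP^1$-bundle over $\mP^1$.

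\begin{lemma}\label{two}
In a $\mP^1$-bundle over $\mA^n$, let $Z$ and $Z'$ be disjoint sections over two different coordinate hyperplanes; we allow $Z'$ to be omitted. The blow up along $Z\cup Z'$ is paved.
\end{lemma}

\begin{proof}
Choose frames $g_1,g_2$ of the rank two bundle over the two hyperplanes, with a common restriction $g_{12}$ to their intersection, in which $Z$ is the section $0$ and $Z'$ the section $\infty$. Pull them back by the coordinate projections. Then $g_1g_{12}^{-1}g_2$ is a frame on $\mA^n$ extending both. Scaling its first vector gives an action of $\Gm$ on the blow up, whose fixed components are copies of $\mA^n$ and $\mA^{n-1}$. Apply (P2).
\end{proof}

\subsection{Attracting sets}
Let $H$ be connected reductive with Lie algebra $\h$, and let $V$ be an $H$-module. A subspace $U\subset V$ stable under a Borel subgroup defines an equivariant family of subspaces $U_F$, where $F$ runs over the flag variety of $H$. Put
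$$X_U(v)=\{F: v\in U_F\}.$$
If $\h v=V$, the orbit map is smooth, and so is $X_U(v)$.

Grade $\h$ and $V$ by a cocharacter $\nu$, and write $v=v_d+v_{d+1}+\cdots$. The limit map $F\mapsto\lim_{t\to0}\nu(t)F$ sends $X_U(v)$ to $X_U(v_d)^\nu$. It is a morphism on each \emph{piece} of $X_U(v)$, that is, on each intersection with an orbit of the parabolic subgroup of $\nu$. For $F\in X_U(v_d)^\nu$ let $O_F\subset V_{d+1}^*$ be the annihilator of $\h_1v_d+(U_F\cap V_{d+1})$, and put
$$Z_r=\{F\in X_U(v_d)^\nu:\ \dim O_F=r,\ \ \xi(v_{d+1})=0\text{ for all }\xi\in O_F\}.$$

\begin{lemma}\label{attract}
Assume that $\h_iv_d+(U_F\cap V_{d+i})=V_{d+i}$ for all $i\ge2$ and all $F\in X_U(v_d)^\nu$. Then the limit map has image $\bigcup_r Z_r$, and the preimage of a locally closed affine space in some $Z_r$ is an affine space. In particular, $X_U(v)$ is paved if all $Z_r$ are.
\end{lemma}

\begin{proof}
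Over an affine space of $\nu$-fixed flags we can write $F=g(F)F_0$, where $g$ is a morphism to the centralizer of $\nu$. A flag with limit $F$ is uniquely $g(F)u_1u_2\cdots F_0$, where $u_i$ lies in the product of the root subgroups of degree $i$ not fixing $F_0$. The equation of $X_U(v)$ in degree $d+i$ involves only $F,u_1,\dots,u_i$. It is affine linear in $u_i$, and its linear part is induced by $\h_i\to V_{d+i}/(U_F\cap V_{d+i})$, $x\mapsto xv_d$. For $i=1$ it is solvable exactly over $\bigcup Z_r$, with constant rank on each $Z_r$. For $i\ge2$ its linear part is onto. Now use (P1), ordering the pieces by closure and the $Z_r$ by decreasing $r$.
\end{proof}

Let $\n_F$ be the Lie algebra of the unipotent radical of $F\in\cB$, so that $\cB_N=X_\n(N)$. Let $G_{\ge i}$, for $i\ge1$, be generated by the root subgroups of degree at least $i$. Lemma~\ref{attract} also holds for $\cB^u$ with $u\in G_{\ge2}$, if $v_2+v_3$ is taken to be the image of $u$ in $G_{\ge2}/G_{\ge4}=\g_2\oplus\g_3$. To see this, use root coordinates on $G_{\ge2}$. By Chevalley's commutator formula the equations have the same shape and the same linear parts.

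We say that $v$ is \emph{of toric type} if $\h v=V$ and $v$ is fixed by a regular cocharacter $\nu$. By Lemma~\ref{attract}, the Schubert cells of $\nu$ then cut out a paving of every $X_U(v)$. A general representation of a quiver of type $A$ is of toric type. So are the multiplication $E\otimes\Sym^nE\to\Sym^{n+1}E$ and its transpose, where $\dim E=2$: they are rigid Kronecker modules, fixed by $SL(E)$.

\subsection{Nilpotent and unipotent classes}
By \cite{BC}, the Dynkin cocharacters $\lambda$ of the complex nilpotent orbits come from the distinguished weighted diagrams of Levi subgroups $L$. We view $\lambda$ as a cocharacter of $G$. It defines a grading $\g=\bigoplus\g_j$ and a parabolic subgroup $P$ with Levi factor $G_0$. Let $S$ be the connected center of $L$, let $\g^\chi$ be the weight spaces of $S$, and let $e$ be a general element of $\Lie L\cap\g_2$. We call $\lambda$ and $e$ \emph{distinguished} if $L=G$. We need three known results.

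\begin{itemize}
\item[(N1)] (Clarke and Premet \cite{CP}.) The elements of $\g_2$ for which $\lambda$ is optimal in Kempf's sense form a dense open set $\g_2^\circ$. Every nilpotent element is conjugate into $\g_2^\circ+\g_{\ge3}$ for a unique class of $\lambda$. An element of $G$ carrying one point of this set to another lies in $P$. Every unipotent element is conjugate, for some $\lambda$, to an element of $G_{\ge2}$ with image in $\g_2^\circ$.
\item[(N2)] (\cite{HS}, \cite{LS}.) If $G$ is simple and $p\ne2$, the number of nilpotent orbits is the same as over $\mathbb C$, except that there is one more for $G_2$ and for $E_8$ when $p=3$.
\item[(N3)] (\cite[Chapter 5]{Ja}.) If $p$ is zero or good, then $[e,\g_{j-2}]=\g_j$ for $j\ge3$.
\end{itemize}
Note that $e\in\g_2^\circ$. Indeed, Kempf's parabolic subgroup of $e$ contains $S$, so an optimal cocharacter can be chosen in $L$, and we can apply (N1) to $L$. Neither these facts nor Theorem~\ref{main} are affected by central isogenies.

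\section{Reductions in bad characteristic}

From now on $p\ne2$. Call $\lambda$ \emph{anomalous} if $p=3$ and $(G,L)$ has type $(G_2,\tilde A_1)$ or $(E_8,A_7)$, where $\tilde A_1$ corresponds to a short root. For reductive $G$ this is to be understood in some simple factor.

In the first case $\g_3\ne0$ is the top degree, and $[e,\g_1]=0$ because the structure constants are $\pm3$. In the second case the nonzero weight spaces of $S$ are $\g^\chi=\Lambda^3k^8$, $\g^{2\chi}=\Lambda^6k^8$, $\g^{3\chi}=k^8$ and their duals. Label the basis of $k^8$ by the degrees $\pm1,\pm3,\pm5,\pm7$. A root of $\g^\chi$ is then a triple of labels, its degree is their sum, and $e$ acts by adding $2$ to a label.

\begin{lemma}\label{A7}
For $(E_8,A_7)$ and $p=3$, the map $\ad e:\g^\chi_{j-2}\to\g^\chi_j$ is onto for $j>3$. For $j=3$ its image is the kernel of a linear form which is nonzero on every root vector of $\g_3^\chi$. The same holds for $-\chi$.
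\end{lemma}

\begin{proof}
Let a linear form take the values $x_1,\dots,x_6$ on the triples of degree $3$,
$$(3,1,-1),\ (5,3,-5),\ (7,3,-7),\ (5,1,-3),\ (7,1,-5),\ (7,-1,-3).$$
It kills the images of the six triples of degree $1$ if and only if
$$x_1+x_4=x_4+x_6=x_5+x_6=x_3+x_5=x_2+x_3=x_2+x_4+x_5=0.$$
For $p=3$ the solutions are the multiples of $(-1,1,-1,1,1,-1)$.

By duality, it remains to show that $e$ is injective in degrees $\le-5$. In degrees $\le-7$ no triple contains $7$. Given a nonzero vector, choose a term with the largest possible label and raise that label; the resulting term cannot cancel. In degree $-5$ there are five triples. The coefficients of $(1,-1,-3)$, $(3,1,-7)$, $(3,-1,-5)$, $(5,-1,-7)$, $(7,-3,-7)$ in their images form a triangular matrix with ones on the diagonal.
\end{proof}

\begin{cor}\label{dense}
We always have $\g_2^\circ=G_0e$. If $\lambda$ is not anomalous, $Pe$ is dense in $\g_{\ge2}$.
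\end{cor}

\begin{proof}
We may take $G$ simple. If $\lambda$ is anomalous, choose $z\in\g_3\setminus[e,\g_1]$. Then $e$ and $e+z$ are not conjugate under $P$, hence not under $G$. This accounts for the extra orbit in (N2). So $\g_2^\circ+\g_{\ge3}$ is the union of these two $P$-orbits, and for every other $\lambda$ it is a single $P$-orbit.
\end{proof}

The next result replaces the smoothness arguments of \cite{DLP}.

\begin{prop}\label{trans}
Suppose that $\lambda$ is not anomalous.
\begin{enumerate}
\item $[e,\g^\chi_{j-2}]=\g^\chi_j$ for $\chi\ne0$ and $j\ge2$.
\item $[e,\g_{j-2}]=\g_j$ if $j\ge3$ and $p$ does not divide $j-2$.
\item $[e,\g_{j-2}]+(\n_F\cap\g_j)=\g_j$ for all $j\ge3$ and $F\in\cB_e^\lambda$.
\end{enumerate}
If $G$ is simple and $\lambda$ is anomalous, then $[e,\g_{j-2}]=\g_j$ for $j\ge4$.
\end{prop}

\begin{proof}
We start from a classical remark. Let $\mathfrak a$ be a space of endomorphisms of $V$, and let $\dim\mathfrak av$ be maximal at $v$. If $x\in\mathfrak a$ kills $v$, then $xV\subset\mathfrak av$. For if $xw\notin\mathfrak av$, then $\mathfrak a(v+tw)$ has larger dimension for general $t$.

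For (1), replace $G$ by the reductive subgroup whose roots restrict to integer multiples of $\chi$. There $\lambda$ is still not anomalous. Let $\Gm$ act with weight $i$ on $\g^{i\chi}$. By Corollary~\ref{dense} the remark applies to $V=\g_{\ge2}$, $v=e$ and $\mathfrak a=\Lie(P\rtimes\Gm)$. The generator of $\Lie\Gm$ kills $e$ and is the identity on $\g^\chi$, which gives (1). The same argument applies to the weights $\pm2\chi,\pm3\chi$ of $(E_8,A_7)$, where the subgroups have types $D_8$ and $A_8$. Together with Lemma~\ref{A7}, and (N3) for $L$, this proves the last assertion. For (2), take $\mathfrak a=\ad\Lie P+k\cdot\mathrm{id}$ and the element acting as $j-2$ on $\g_j$.

We prove (3) by induction on the semisimple rank. For $e'\in\g_2$, an \emph{obstruction} in degree $j$ is a pair $(F,[\xi])\in\cB_{e'}^\lambda\times\mP(\g_j^*)$ such that $\xi$ kills $[e',\g_{j-2}]+(\n_F\cap\g_j)$. The obstructions form a projective variety. If $e$ has one, it has one fixed by $S$. By (1) its weight is zero, so it restricts to an obstruction for $L$. We may therefore assume that $G$ is simple and $e$ is distinguished, and by (N3) that $G$ is exceptional and $p$ is bad. The grading is even, so by (2) only the degrees
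\begin{equation}\label{deg}
j\equiv2\pmod{2p},\qquad j\ge 2p+2\ge8
\end{equation}
matter. This disposes of $G_2(a_1)$ and $F_4(a_3)$, whose top degrees are $4$ and $6$. If $e$ is regular, then $\cB_e^\lambda=\{P\}$ and (3) is clear. In the remaining cases it suffices to find, for each $j$, one $e'\in\g_2$ without obstruction, because such elements form a $G_0$-stable open set.

Let $\theta$ be a long root, and let $\g=\g^{-2}\oplus\dots\oplus\g^2$ be the grading by $\theta^\vee$. The Levi subalgebra $\g^0$ has type $C_3,A_5,D_6,E_7$ for $G=F_4,E_6,E_7,E_8$. Take a distinguished pair $(\lambda_0,e_0)$ for it, and put $\lambda=\lambda_0+t\theta^\vee$ as in the table below. The middle column lists the highest weights of the $\mathfrak{sl}_2$ of $e_0$ on $\g^1$, over $\mathbb C$.

\begin{center}
\begin{tabular}{|l|l|l|}
\hline
$e_0$ & highest weights & $t$ and the class of $\lambda$\\
\hline
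$C_3$ & $9,3$ & $1:F_4(a_2)$,\quad $5:F_4(a_1)$\\
$A_5$ & $9,5,3$ & $1:E_6(a_3)$,\quad $7:E_6(a_1)$\\
$D_6$ & $15,9,5$ & $1:E_7(a_3)$,\quad $7:E_7(a_2)$,\quad $11:E_7(a_1)$\\
$D_6(a_1)$ & $11,9,5,3$ & $1:E_7(a_4)$\\
$D_6(a_2)$ & $9,7,5,3,3$ & $1:E_7(a_5)$\\
$E_7$ & $27,17,9$ & $1:E_8(a_3)$,\quad $11:E_8(a_2)$,\quad $19:E_8(a_1)$\\
$E_7(a_1)$ & $21,15,11,5$ & $1:E_8(b_4)$,\quad $7:E_8(a_4)$\\
$E_7(a_2)$ & $17,15,9,7,3$ & $1:E_8(b_5)$,\quad $5:E_8(a_5)$\\
$E_7(a_3)$ & $15,11,9,9,5,1$ & $3:E_8(a_6)$\\
$E_7(a_4)$ & $11,9,9,7,5,3,3,1$ & $5:E_8(b_6)$\\
$E_7(a_5)$ & $9,7,7,5,5,5,3,3,3$ & $1:E_8(a_7)$\\
\hline
\end{tabular}
\end{center}

These $\lambda$ are residual points in the sense of \cite{HO}, and the last column can be checked as follows. Let $\mu(i)$ be the multiplicity of $i$ in the middle column. Then $\dim\g_0-\dim\g_2$ equals $\mu(1)$ if $t=1$, and $1+\mu(t)-\mu(t-2)$ otherwise. It vanishes in each case, so the even cocharacter $\lambda$ is conjugate to a distinguished one. Its class is determined by $\dim\g_0=\dim\g_0^0+2\sum_{i\ge t}\mu(i)$. All remaining classes occur.

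If $t=1$, put $e'=e_0$. If $t>1$, then $\mu(t-2)>0$, so for dimension reasons $e_0$ kills some nonzero $z'\in\g^1$ of $\lambda_0$-degree $t-2$. The bracket $\g^1\times\g^1\to\g^2$ is nondegenerate. Choose $z\in\g^1$ of $\lambda_0$-degree $2-t$ with $[z,z']\ne0$, and put $e'=e_0+z\in\g_2$. Then $[e',z']$ spans $\g^2$.

In either case, an obstruction for $e'$ in a degree \eqref{deg} vanishes on $\g^2$. Its limit under $\theta^\vee$ is an obstruction for $e_0$, supported on a single $\g^i$ with $|i|\le1$. Induction excludes $i=0$. Part (1), applied to $(\lambda_0,e_0)$, excludes $i=-1$, and also $i=1$ if $j\ge t+2$. This settles all cases with $t\le5$.

Suppose that $t\ge7$ and that $e_0$ is regular in $A_5$, $D_6$ or $E_7$. The module $\g^1$ is minuscule, and its graded parts have dimension at most $3$. So $e_0$ acts between them by matrices of zeros and ones, whose minors have absolute value at most $2$. Their ranks are therefore the same as over $\mathbb C$. The cokernel lies in the $\lambda$-degrees $t-i$, with $i$ in the middle column. These are at most $6$ or equal to $10$, so none satisfies \eqref{deg}.

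There remains $E_8(a_4)$ with $p=3$ and $j=8$. Here take $e'$ regular in the subalgebra of type $D_8$. By (N3) we need only consider the complementary half-spin module. It has a basis indexed by partitions into distinct parts at most $7$. A partition of $i$ has degree $2i-28$, and $e'$ adds a box. By duality we must show that $e'$ is injective for $i=10$:
\begin{gather*}
64\mapsto74+65+641,\qquad 73\mapsto74+731,\qquad 721\mapsto731,\qquad 4321\mapsto5321,\\
631\mapsto731+641+632,\qquad 541\mapsto641+542,\qquad 532\mapsto632+542+5321.
\end{gather*}
The determinant is $\pm2$.
\end{proof}

We now prove Theorem~\ref{main} by induction on the number of roots, and we may assume that $G$ is simple. A cocharacter has the same fixed points on $\cB$ as one of its values. So the induction hypothesis covers fixed loci of cocharacters that scale $N$.

\medskip
\noindent{\bf Reduction 1.} It suffices to pave $\cB_e^\lambda$ when $e$ is distinguished.

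\begin{proof}
By the Jordan decomposition $g=su$, the variety $\cB^g$ is a disjoint union of fixed loci of $u$ in the flag variety of $Z_G(s)^\circ$. So we may take $g=u$ unipotent. The cases $u=1$ and $N=0$ are clear. Otherwise, by (N1) and Corollary~\ref{dense}, we may assume that $u$ or $N$ has leading term $e$. If $\Ad(s)N=cN$, then $s\in P$, and after conjugating by $G_{\ge1}$ we have $s\in G_0$. For $\cB_N^s$ we use Lemma~\ref{attract} with $H=Z_G(s)^\circ$ and $V$ the $c$-eigenspace of $s$. The surjectivity statements of Proposition~\ref{trans} pass to eigenspaces.

Suppose that $\lambda$ is not anomalous. By Proposition~\ref{trans}(3) and Lemma~\ref{attract}, it suffices to pave $(\cB_e^\lambda)^s$, where $s=1$ in the unipotent case. Replace $s$ by $s\lambda(c^{-1/2})$, which fixes $e$. If this element is not central, apply induction to its connected centralizer. This leaves $\cB_e^\lambda$. If $L\ne G$, apply Lemma~\ref{attract} to $G_0$ acting on $\g_2$, with a general cocharacter of $S$. By Proposition~\ref{trans}(1) we are reduced to $(\cB_e^\lambda)^S$, which is paved by induction applied to $L$.

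Suppose that $\lambda$ is anomalous. The hypothesis of Lemma~\ref{attract} holds for $\nu=\lambda$, by the last assertion of Proposition~\ref{trans}. We claim that every component $X$ of $\cB_e^\lambda$ is of one of two kinds:
\begin{itemize}
\item a product of projective lines on which $O_F=0$;
\item a projective line, homogeneous under an $SL_2$ in $G_0$ that fixes $e$.
\end{itemize}
For $G_2$ all components are of the second kind. For $E_8$ the group $G_0$ has type $4A_1$, and
$$\g_2=(E_1\otimes E_2)\oplus(E_2\otimes E_3)\oplus(E_3\otimes E_4)\oplus k,\qquad\dim E_i=2.$$
The element $e$ identifies the four planes. So $X\subset(\mP^1)^4$ is defined by some equalities between consecutive coordinates, one for each of the first three summands not contained in $\n_F$.

Suppose that $O_F\ne0$ somewhere on $X$. Then there is an $S$-fixed pair $(F,[\xi])$ with $\xi\in O_F$, and by symmetry we may assume that $\xi$ is supported on $\g^\chi$. By Lemma~\ref{A7}, $\n_F$ contains no root vector of $\g_3^\chi$. As $\n_F$ contains the simple root vectors of $L$, it contains no root vector of $\g_1^\chi$ either. The three roots of $\g_2^{2\chi}$ are sums of two such roots:
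$$(7,-1,-5)+(5,3,-7),\quad (7,1,-7)+(5,-1,-3),\quad (7,-1,-5)+(3,1,-3).$$
Hence they are not roots of $\n_F$. There is one in each summand $E_i\otimes E_{i+1}$, so $X$ is the diagonal $\mP^1$. This proves the claim.

On a component of the first kind, $X^s$ is a disjoint union of products of projective lines. On one of the second kind, either $X^s$ is finite, or $s$ commutes with the $SL_2$. In the latter case $\dim O_F$ is constant, and each $Z_r\cap X$ is closed in $\mP^1$. In all cases the sets $Z_r$ are paved.
\end{proof}

For a classical group, a distinguished $e$ has Jordan blocks of different sizes. So $\ker e$ contains only finitely many $\lambda$-stable lines. Fixing the first step of the flag expresses $\cB_e^\lambda$ as a disjoint union of varieties covered by induction. We may thus assume that $G$ is exceptional.

The variety $\cB_e^\lambda$ is a disjoint union of varieties $X=X_U(e)$ in the flag variety of $G_0$, with $U=\n_F\cap\g_2$. The $G_0$-module $\g_2$ has one summand for each node labeled $2$ in the diagram of $\lambda$. If $U$ contains a summand, then $X$ depends only on the projection of $e$ to the Levi subalgebra obtained by deleting that node, and it is paved by induction.

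\medskip
\noindent{\bf Reduction 2.} It suffices to pave $X=X_U(e)$ when $G$ is exceptional, $e$ is distinguished and $U$ contains no summand of $\g_2$.
\medskip

If some summand has dimension one, such an $X$ is empty. By the list in \cite{BC}, eleven classes remain. We treat them in turn.

\section{Distinguished nilpotent classes in $G_2$, $F_4$, $E_6$}\label{small}

\noindent{\bf The cases $G_2(a_1)$, $F_4(a_2)$, $E_6(a_3)$.} The flag variety of $G_0$ is $(\mP^1)^r$ with $r=1,2,3$ respectively. There are $r-1$ summands of dimension two, and each of them fixes a different coordinate. Thus $X$ is a closed subset of $\mP^1$.

\medskip
\noindent{\bf The case $F_4(a_3)$.} As in \cite[4.2]{DLP}, $e$ is a pencil of plane conics with four distinct base points. It has three singular members, and the pairs $(q,x)$ with $x\in q$ form the blow up $\Sigma$ of the base points. A point of $X$ is a conic $q$ of the pencil together with a flag $x\in l$.

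The condition $x\in q$ gives a $\mP^1$-bundle over $\Sigma$. If $l$ must also be tangent, meaning $q(x,l)=0$, we get the blow up of $\Sigma$ at the three nodes. If $x$ must be a base point, these two varieties are replaced by four copies of $\mP^1\times\mP^1$ or of $\mP^1$. Any stronger condition is impossible or makes $q$ singular, and then $X$ is a disjoint union of projective lines and points.

\section{Distinguished nilpotent classes in $E_7$}

The two classes of $E_7$ and three classes of $E_8$ have a common description. In each of them $e$ includes general linear maps
$$\varphi:A\otimes B\to C,\qquad\psi:C\to D,\qquad\dim A=2,$$
with the following dimensions.

\begin{center}
\begin{tabular}{|l|c|c|c|c|c|}
\hline
 & $E_7(a_4)$ & $E_8(a_5)$ & $E_7(a_5)$ & $E_8(a_6)$ & $E_8(b_6)$\\
\hline
$\dim B,\dim C,\dim D$ & $2,3,1$ & $2,3,2$ & $3,3,1$ & $3,3,2$ & $3,4,1$\\
\hline
\end{tabular}
\end{center}

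In the first two cases $e$ also includes a vector in $B$. A flag consists of a line $a\subset A$ and complete flags $B_\bullet,C_\bullet,D_\bullet$. We often use the same letter for a line and a vector spanning it. The subspace $U$ imposes conditions $\varphi(J_j)\subset C_j$, where $J_0\subset J_1\subset\cdots$ are sums of spaces $a\otimes B_i$ and $A\otimes B_i$. It also imposes conditions $\psi(C_i)\subset D_j$. By Reduction 2 these include $\psi(C_1)\subset D_{\dim D-1}$.

\subsection{The case $E_7(a_4)$}\label{a4}
We treat $E_8(a_5)$ at the same time. By Reduction 2 the line $B_1$ is fixed. If $\varphi(a\otimes B)\subset C_2$ is not imposed, all conditions concern the general quiver representation $A\otimes B_1\to C\to D$, which is of toric type.

Otherwise identify $\varphi$ with the multiplication of binary linear forms. Then $C_2=aB$, and the pairs $(a,C_1)$ form a $\mP^1$-bundle over $\mP^1$. If $\dim D=2$, the condition $\psi(C_1)\subset D_1$ blows up the two points where $C_1=\ker\psi$. Each further condition that can be satisfied defines a section or a disjoint union of components of fibers. So $X$ is this surface, or a disjoint union of projective lines and points.

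\subsection{The case $E_7(a_5)$}
Let $C'=\ker\psi$, and let $B'$ be the line with $\varphi(A\otimes B')\subset C'$. The maps $A\otimes B'\to C'$ and $A\otimes B/B'\to C/C'$ identify $A$, $B/B'$ and $C'$ with one plane $E$. Let $\nu$ have weight $1$ on $B'$ and $C'$, and weight $0$ on complements and on $A$ and $D$.

We apply Lemma~\ref{attract}, with $e=v_0+v_1$, $V_2=0$ and $V_1^*\cong E^{\otimes3}$. The two summands of $\h_1$ impose symmetry in the first two factors, and in the first and third. So the annihilator of $\h_1v_0$ is the space of symmetric tensors. The cubic form $f(x)=\langle x^{\otimes3},v_1\rangle$ is nonzero.

A $\nu$-fixed flag gives a point $(a,y,z)\in\mP(E)^3$, with $y\subset B/B'$ and $z\subset C'$. A nonempty component of $X_U(v_0)^\nu$ is defined by some of the equations $a=y$ and $a=z$. Let $J\subset E^{\otimes3}$ be the annihilator of $U_F\cap V_1$.

Suppose that $J\subset E\otimes E\otimes z$. Then $O_F$ is $0$ or $kz^{\otimes3}$, and this depends only on which of the equalities $a=z$, $y=z$ hold. Partition the component accordingly. Each part is an affine bundle over the line of $z$. It contributes to some $Z_r$ either entirely or through its fibers over the roots of $f$.

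Suppose that $J\not\subset E\otimes E\otimes z$. Since $C_1\subset C'$, a condition $\varphi(a\otimes B_i)=0$ with $B_i\not\subset B'$ must be imposed. Then $a=y$ and $a^{\otimes3}\in O_F$, so $f(a)=0$ on the sets $Z_r$. For each root $a$, the dimension of $O_F$ is constant on the affine line $z\ne a$. Thus the $Z_r$ are paved by affine lines and points.

\section{Distinguished nilpotent classes in $E_8$}

The class $E_8(a_5)$ was treated in \ref{a4}. For $E_8(a_4)$ the flag variety is $(\mP^1)^4$. Two summands of dimension two fix two coordinates, and an invertible $2\times2$ matrix then fixes a third. So $X$ is closed in $\mP^1$. Three classes remain.

\subsection{The case $E_8(a_6)$}
In suitable bases $\varphi(a\otimes b_i)=\ell_i(a)c_i$ for $i=1,2,3$, where $\ell_3=\ell_1+\ell_2$, and $\ker\psi$ is spanned by $c=c_1+c_2+c_3$. Put $a_i=\ker\ell_i$. Let $X'$ be the variety of flags $(a,B_\bullet,C_\bullet)$ satisfying the conditions on $\varphi$ alone. The orbit map of $\varphi$ is smooth, so $X'$ is smooth. The map $X'\to\mP(C)$ given by $C_1$ is equivariant for the diagonal torus, so it is a product with smooth fiber over the open orbit of that torus.

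If $J_0\ne0$ and $X'\neq\varnothing$, then $J_0=a\otimes B_1$ and $(a,B_1)=(a_i,b_i)$ for some $i$. In the next paragraph we treat the three values of $i$ separately, and renumber so that $i=1$.

On the chart $C_1=\langle sc_1+tc_2+c_3\rangle$, use the basis $c_1,c_2$ of $C/C_1$ and put $b_3'=b_3+sb_1+tb_2$. Modulo $C_1$, the map $\varphi$ becomes
$$b_1\mapsto\ell_1c_1,\qquad b_3'\mapsto-s\ell_2c_1-t\ell_1c_2,\qquad b_2\mapsto\ell_2c_2.$$
Give $b_1,c_1,b_3',c_2,b_2$ the weights $2,1,0,-1,-2$, and give $a_1,a_2$ the weights $1,-1$. This defines an action of $\Gm$ on $X'$ over the chart, preserving the fibers. Each fixed component consists of coordinate flags over a coordinate subspace of the chart. By (P2), the fiber $X'_c$ over $c$ is paved, and so is the pullback of $X'$ to the blow up of the chart at $c$. The part of $X'$ over the line at infinity is a union of attracting sets for a suitable regular cocharacter of the diagonal torus. The fixed components are closed subsets of $\mP(A)$, so this part is paved too.

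If $\psi(C_1)\subset D_1$ is the only condition on $\psi$, then $X$ is the pullback of $X'$ to the blow up of $\mP(C)$ at $c$. If $\psi(C_1)=0$ is imposed, then $X$ is $X'_c$ or $X'_c\times\mP^1$. These cases are done.

In the remaining case $c\in C_2$ and $D_1=\psi(C_2)$. The closed subset $C_1=c$ is $X'_c$, and we must pave its complement $X''$. Identify $\psi\varphi$ with the map
$$E\otimes\Sym^2E\to E,\qquad a\otimes x^2\mapsto\det(a,x)\,x,$$
so that $b_i=a_i^2$ as lines. This tensor is of toric type. Let $Y$ be the variety of $(a,B_\bullet,D_1)$ with $\psi\varphi(J_2)\subset D_1$. For each point of $\mP(E)$, it is paved by the Schubert cells of the flags fixed by the corresponding Borel subgroup of $SL(E)$. We describe $X''$ over $Y$.

\begin{itemize}
\item If $J_1=0$, it is an $\mA^1$-bundle over $Y$.
\item If $J_1=a\otimes B_1$, the closed subset $\varphi(J_1)=0$ is an $\mA^1$-bundle over the three loci $(a,B_1)=(a_i,a_i^2)$. If $J_0=0$, there is also an open part, isomorphic to $Y\cap\{B_1\ne a^2\}$. This is a homogeneous bundle over $\mP(A)$ whose fiber is a union of cells.
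\item If $J_1=A\otimes B_1$, it is isomorphic to the union of the loci $B_1=a_i^2$. If $J_1=a\otimes B_2$, it is isomorphic to the union of the loci $a=a_i$, $a_i^2\in B_2$. In both cases $J_0\ne0$ adds the condition $(a,B_1)=(a_i,a_i^2)$.
\item For larger $J_1$ it is finite.
\end{itemize}
Each locus indexed by $i$ is a union of cells for the point $a_i$. So $X''$ is paved.

\subsection{The case $E_8(b_6)$}
Here $\varphi$ is the multiplication $E\otimes\Sym^2E\to\Sym^3E$ of binary forms in $u,w$. The secants of the twisted cubic fill $\mP^3$, so we may take $\psi$ to be the sum of the coefficients of $u^3$ and $w^3$. For $p=3$ its orbit map is inseparable, and we shall not assume that the equations of $X$ are transversal. Note that $aB\ne\ker\psi$ for all $a$. Also, $q_0=uw$ spans the only line $q\subset B$ with $Aq\subset\ker\psi$.

If no condition $AB_i\subset C_j$ is imposed, the conditions concern only the quiver representation $B\xrightarrow{a}C\to k$. This is the general representation for every $a$, and the family is trivial over an affine line in $\mP(A)$. So $X$ is paved.

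\subsubsection*{Case $AB_2\subset C_3$}
Then $B_2=xE$ and $C_3=x\Sym^2E$ for some $x\in\mP(E)$. Divide by $x$, so that $B_1$ becomes a line $y\subset E$ and $C_1\subset C_2$ becomes a flag in $\Sym^2E$. As $x$ varies, the kernel of $\psi(x\,\cdot)$ runs through the planes containing $q_0$.

If $aB\subset C_3$ is not imposed, $X$ is therefore a variety $X_U$ for the pair of maps $E\otimes E\to\Sym^2E\to\Sym^2E/q_0$. This pair is of toric type: the diagonal torus fixes $q_0$, and $\mathfrak{gl}(E)q_0=\Sym^2E$.

If $aB\subset C_3$ is imposed, then $x=a$. If $Ey=C_2$ is not imposed, we again have a family of general quiver representations $E\to\Sym^2E\to k$ over $\mP(A)$. If it is imposed, the condition $\psi(aC_1)=0$ defines the blow up of $\mP^1\times\mP^1$ at the two points where $ay=q_0$. The possible further conditions $C_1=ay$, $a=y$ and $\psi(aC_2)=0$ define, respectively, two sections over $\mP(A)$ and the pair of exceptional curves. In all cases $X$ is paved.

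\subsubsection*{The remaining case}
Now $Aq\subset C_3$ is imposed, where $q=B_1$, and $AB_2\subset C_3$ is not. Let $Y_0=\{(a,q):\psi(aq)=0\}$, and let $Y_1$ be its complement in $\mP(A)\times\mP(B)$. They are a $\mP^1$-bundle and an $\mA^2$-bundle over $\mP(A)$. The divisor $R$ where $a$ divides $q$ cuts out a section of $Y_0$ and an $\mA^1$-subbundle of $Y_1$. The section $R'=\{q=q_0\}$ of $Y_0$ meets $R$ transversally in two points.

Work over $Y=Y_0$ or $Y_1$, and partition $X$ by the first $j$ with $aq\subset C_j$. Every nonzero $\varphi(J_i)$ contains $aq$. Over $Y_1$, a condition $\psi(C_i)=0$ is either impossible or just prescribes the lift of $C_i$ from $C/aq$. Hence passing to the induced flag $\bar C_1\subset\bar C_2$ in $C/aq$ makes each nonempty part an affine bundle over a variety $\bar X$ of the following kind. Put
$$\pi=Aq/aq,\qquad \bar B=aB_2/aq\ \subset\ \Pi=aB/aq,\qquad\Pi'=\ker\psi/aq,$$
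where $\Pi'$ is defined and used only over $Y_0$, and $\Pi'\ne\Pi$. Then $\bar X$ consists of the $(a,q,\bar B,\bar C_1,\bar C_2)$ with $\pi\subset\bar C_2$ that satisfy some of the conditions
$$\bar B\subset\bar C_2,\quad\bar C_1\subset\Pi';\qquad \bar C_2=\Pi,\quad\bar C_2=\Pi',\quad\bar C_1=\pi,\quad\bar C_1=\bar B.$$

Let $\tilde Y\to Y$ be the $\mP^1$-bundle of planes $\bar C_2\supset\pi$. The loci $Z=\{\bar C_2=\Pi\}$ and $Z'=\{\bar C_2=\Pi'\}$ are disjoint sections over $R$ and $R'$. We claim that the blow up of $\tilde Y$ along either or both of them is paved.

For $Y_1$ this is Lemma~\ref{two}, applied over the two cells of $\mP(A)$. For $Y_0$, first remove the fiber through one point of $R\cap R'$. Over that fiber we have a ruled surface blown up in at most two points. Over the remaining affine line, choose a coordinate $t$ and homogeneous fiber coordinates $[r_0:r_1]$ in which $R$ and $R'$ are $r_0=0$ and $r_0+tr_1=0$. The section $r_1=0$ misses both. In its complement $\mA^2$ they are coordinate axes, so Lemma~\ref{two} proves the claim.

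We can now list the varieties $\bar X$.
\begin{itemize}
\item If no equality is imposed, each of $\bar B$, $\bar C_1$ either moves in a $\mP^1$ or produces the blow up along $Z$, $Z'$ respectively.
\item If $\bar C_2=\Pi$ or $\bar C_2=\Pi'$, each of the two lines moves in a $\mP^1$, or equals $\pi$, $\Pi\cap\Pi'$ or the other line. So $\bar X$ is a tower of $\mP^1$-bundles over $R$, $R'$ or $R\cap R'$.
\item If neither of these holds and $\bar C_1=\pi$, the base is $Y$, $R$, $R'$ or $R\cap R'$. If $\bar B=\pi$, then $\bar X$ is the restriction of $\tilde Y$ to this base. Otherwise the base is $Y$ or $R'$, and $\bar X$ is a $\mP^1$-bundle over that restriction or its blow up along $Z$. Over $R'$ the center is two reduced points.
\item If the only equality is $\bar C_1=\bar B$, we get the blow up of $\tilde Y$ along $Z$. If in addition $\bar C_1\subset\Pi'$, we get instead the blow up of $Y_0$ at $R\cap R'$.
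\end{itemize}
All of these are paved.

\subsection{The case $E_8(a_7)$}
Now $e$ is a general linear system $(\omega_a)_{a\in A}$ of alternating forms on $W$, with $\dim A=4$ and $\dim W=5$. This is the space that parametrizes quintic extensions in \cite{WY}. The variety $X$ consists of the flags $(A_\bullet,W_\bullet)$ such that
$$\omega_a(W_i,W_j)=0\qquad\text{for all }a\in A_h\text{ and }(h;ij)\in I.$$
Here $ij$ is an unordered pair of distinct indices, and $I$ is closed under decreasing indices. We call $h+i+j$ the \emph{level} of $(h;ij)$.

The system has finitely many members of rank two. Let $\omega_\eta$ be one of them, with kernel $K$ of dimension three, and let $\Pi$ be a complement of $K$ in $W$. The pairs $(e,[\eta])$ form an irreducible variety, generically finite over $\g_2$, so our pair is general. We can therefore identify a complement of $\eta$ in $A$ with $K$, and adjust $\Pi$, so that
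\begin{equation}\label{nf}
\omega_a(x,x')=\det(a,x,x'),\qquad\omega_a(\pi,x)=Q_\pi(a,x)\qquad(a,x,x'\in K,\ \pi\in\Pi).
\end{equation}
Here $(Q_\pi)$ is a pencil of symmetric forms, that is, of conics in $\mP(K)$, with four distinct base points.

Grade $V=\g_2$ by a cocharacter $\nu$ as follows. For $a$ in the complement, the components of $\omega_a$ on $\Lambda^2K$, $\Pi\otimes K$, $\Lambda^2\Pi$ have degrees $0,1,2$. Those of $\omega_\eta$ have degrees $-2,-1,0$. Then $\h_1=\Hom(\Pi,K)$ and $\h_2=\Hom(A/\eta,k\eta)$. One sees from \eqref{nf} that $\h_iv_0=V_i$ for $i\ne1$, and that $\h_1v_0$ consists of the pencils of alternating forms on $K$. Since $\mathfrak{gl}(K)\times\mathfrak{gl}(\Pi)$ moves $Q$ onto all symmetric pencils, $\h e=V$. Hence $X$ is smooth, and Lemma~\ref{attract} applies.

A piece is specified by the first $r$ with $\eta\in A_r$, and by the indices $j_1<j_2<j_3$ at which $W_j\cap K$ jumps. Let $h_1<h_2<h_3$ and $i_1<i_2$ be the complementary indices. The limit of a point of the piece consists of:
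\begin{itemize}
\item the conic $q=Q_\pi$, where $\pi$ spans the image of $W_{i_1}$ in $\Pi$;
\item the flag $K_\bullet=(x\subset l\subset K)$ induced by $W_\bullet$;
\item the flag $K'_\bullet=(y\subset m\subset K)$ induced by $A_\bullet$.
\end{itemize}
In degree zero, the condition $(r;i_1i_2)$ cannot be satisfied, and $(h_1;j_1j_2)$ says $y\in l$. Any further condition implies $l=m$ or $x=y$; in particular $(h_2;j_1j_2)$ says $l=m$. In degree one, put
$$M_t=\sum_{(h_\alpha;\,i_tj_\beta)\in I}K'_\alpha\otimes K_\beta\qquad(t=1,2),$$
so that $M_2\subset M_1$. The vanishing of $O_F$ on $v_1$ means:
\begin{equation}\label{cond}
\text{$q$ kills the symmetric tensors in $M_1$, and the whole pencil kills those in $M_2$.}
\end{equation}
The dimension of $O_F$ is the sum of the dimensions of these two spaces of symmetric tensors. It is constant on each relative position of the two flags. We number the positions as follows:
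\begin{center}
(0) $x=y$, $l=m$;\qquad (1) $x=y$, $l\ne m$;\qquad (2) $x\ne y$, $l=m$;\\
(3) exactly one of $x\in m$, $y\in l$ holds;\qquad (4) neither holds.
\end{center}

We shall need a paving of
$$\cZ=\{(q,x,y):x,y\in q,\ x\ne y\}.$$
Fix a base point $b$. Write each singular conic as $\Lambda\cup\Lambda'$ with $b\in\Lambda$, and call its node $n$. The following sets partition $\cZ$, and each initial union of them is closed. The first, third and fourth occur once for each singular conic.
\begin{gather*}
\cZ_1=\{x,y\in\Lambda\},\qquad\cZ_2=\{y=b,\ q(x,y)\ne0\},\qquad\cZ_3=\{y\in\Lambda\setminus b,\ x\in\Lambda'\setminus n\},\\
\cZ_4=\{y\in\Lambda'\setminus n,\ x\in\Lambda'\},\qquad\cZ_5=\{q(b,y)\ne0,\ q(x,y)\ne0\}.
\end{gather*}
The non-tangent lines through a smooth point of a conic form an affine line. So each of these sets is an affine bundle over a point or over $\mP^1$. Thus $\cZ$ is paved. So is the subset where $y$ is a given base point, which we may take to be $b$, and likewise for $x$. Fixing both points gives $\mP^1$.

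Put $M^*=y\otimes K+m\otimes l+K\otimes x$.

\begin{lemma}\label{bruhat}
In a fixed relative position, the locus \eqref{cond} is paved, except possibly in positions {\rm(3)} and {\rm(4)} when $M_1=M^*$.
\end{lemma}

\begin{proof}
Call $x$ and $y$, and also $l\cap m$ in position (4), the marked points. Choose a basis $\epsilon_1,\epsilon_2,\epsilon_3$ adapted to both flags. The symmetric tensors in $M_t$ are spanned by monomials. If $\epsilon_i\epsilon_j$ occurs, then for each of the two flags the square of the factor that comes first in it also occurs. The conics have no common tangent at a base point. So, on a nonempty locus, $M_2$ only requires some marked points to be base points.

Suppose that $M_1$ forces a coordinate line to lie in $q$, or a coordinate point to be singular. Then $q$ is one of three conics. Choose in turn the lines required to be components of $q$, the marked points required to be the node or a base point, the other marked points on $q$, and the remaining points and lines. At most two marked points lie on one component. The only open conditions are that the second of them differs from the first, that a point off one component is not the node, and that a remaining point or line avoids one given line or point. So each choice ranges over a finite set, a projective line or an affine space, and the locus is paved.

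Otherwise $M_1$ requires some marked points to lie on $q$, and at most one line to be tangent at one of them. With at most one point on $q$, the locus is an affine bundle over one of the varieties listed for $F_4(a_3)$ in Section~\ref{small}, or over their ambient flag variety. With two points and no tangency, it is an affine bundle over $\cZ$ or over one of the subsets of $\cZ$ just paved.

Two possibilities are left: two points and a tangency in position (3), and three points in position (4). In both, $M_1$ must contain each of $y\otimes K$, $m\otimes l$ and $K\otimes x$. If $M_1\ne M^*$, it contains $m\otimes K$ or $K\otimes l$, and a line lies in $q$.
\end{proof}

To handle $M^*$ we need strata that cross relative positions. For $(q,x,y)\in\cZ$ there is a unique bilinear form $\beta$ on $K$ with symmetric part $q$ and $\beta(y,\cdot)=\beta(\cdot,x)=0$. For $x\ne y$, the symmetric tensors in $M^*$ form a space of dimension three. The conic $q$ kills them exactly on
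$$\cN=\{(q,x,y,l,m):(q,x,y)\in\cZ,\ \beta(m,l)=0\}.$$
Let $\cN'\subset\cN$ be the closed subset $x\in m$, and let $\cN^+$ be its complement. By \emph{transposition} we mean the exchange of the two flags. Let $\cN''=\{y\in l\}$ be the transpose of $\cN'$.

\begin{lemma}\label{N}
The varieties $\cN'$ and $\cN^+$ are paved, and so is the subset of $\cN'$ where $x$ is a base point.
\end{lemma}

\begin{proof}
On $\cN'$ the line $m$ is $xy$, and the condition says that $l$ is tangent at $x$. This determines $l$ unless $x=n$, which happens only over $\cZ_1$ and $\cZ_4$. There we take as strata the section $l=xy$ and the affine plane $\{x=n,\ l\ne xy\}$. The subset where $x$ is a base point is isomorphic to the corresponding subset of $\cZ$.

For $\cN^+$ we use the following strata.

(a) \emph{Over $\cZ_1$ and $\cZ_4$.} If $l=xy$, then $m\ne xy$ is tangent at $y$, so $y=n$; this gives an affine plane over $\cZ_1$. If $l\ne xy$, the condition is that $l\cap m$ lies on the other component of $q$, away from $n$. This gives an $\mA^1$-bundle.

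(b) \emph{Over $\cZ_3$.} Here $\beta$ has rank one, and the condition is that $l=\Lambda'$ or $m=\Lambda$. Both $\{l=\Lambda'\}$ and $\{l\ne\Lambda',\ m=\Lambda\}$ are isomorphic to $\mA^3$.

(c) \emph{Over $\cZ_2$ and $\cZ_5$.} Locally normalize $q(x,y)=1$, let $\epsilon$ span the orthogonal complement of $x$ and $y$, and put $\delta=q(\epsilon,\epsilon)$. Write $m=\langle y,\epsilon+zx\rangle$ and $l=\langle x,u\epsilon+wy\rangle$. The equation is $\delta u+2zw=0$. The part $w\ne0$ is a line bundle, with zero section $l=xy$. The part $w=0$ is an $\mA^1$-bundle over the locus $\delta=0$, which consists of three affine spaces.
\end{proof}

\subsection{Pavings for $E_8(a_7)$}
Call a nonempty piece \emph{critical} if $M_1=M^*$ and the conditions in degree zero impose at most $y\in l$. All other pieces are paved by Lemmas~\ref{attract} and~\ref{bruhat}. So is the closed subset $x=y$ of a critical piece. A critical piece has $i_1=1$, since otherwise $(h_2;i_1j_2)\in I$ would imply $(h_2;j_1j_2)\in I$.

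On a critical piece, Lemma~\ref{N} and its transpose pave the part $x\ne y$ in the following cases. In each entry, $\dim O_F$ is constant on each of the sets listed.

\begin{center}
\begin{tabular}{|l|l|l|}
\hline
$M_2$ & $y\in l$ not imposed & $y\in l$ imposed\\
\hline
$0$ or $y\otimes x$ & $\cN$ & $\cN''$\\
$y\otimes l$ & $\cN\setminus\cN''$,\quad $\cN''\cap\{y\text{ a base point}\}$ & $\cN''\cap\{y\text{ a base point}\}$\\
$m\otimes x$ & $\cN^+$,\quad $\cN'\cap\{x\text{ a base point}\}$ & treated below\\
\hline
\end{tabular}
\end{center}

\subsubsection*{Case where $I$ has an element of level $8$}
We choose $\eta$ to suit the component of $X$. At each point of $X$ there is a member of rank two whose kernel has the property stated below. The property is closed, there are finitely many such members, and $X$ is smooth. So one member serves for a whole connected component.

Suppose that $I$ contains $(1;25)$, $(2;15)$, $(3;14)$ or $(4;13)$. In the first case $A_1$ has rank two and $W_1\subset K$. In the others, a pencil in $A$ has $W_1$ in its kernel, and the Pfaffian on $W/W_1$ vanishes at some member. So again $W_1\subset K$, and no critical piece occurs.

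Suppose next that $I$ contains none of these, but contains $(1;34)$ or $(2;24)$. Some member of $A_2$ vanishes on $W_4\times W_4$, so it has rank two and $K\subset W_4$. In a critical piece $(i_1,i_2)=(1,5)$, and $M_2=0$ because $(1;25)\notin I$. The table applies.

The last possibility is $(3;23)\in I$. Then $A_3$ gives a net of $3\times2$ matrices $W_3\to(W/W_3)^*$, and one of them has rank at most one. That member has rank two, and $\dim(W_3\cap K)\ge2$. Hence $(h_2;j_1j_2)\in I$, and no critical piece occurs.

\subsubsection*{Case where all levels are at most $7$}
Fix any $\eta$. In a critical piece $i_2+j_\beta\ge\beta+4$, so $M_2\subset y\otimes l+m\otimes x$. A critical piece not covered by the table therefore has $m\otimes x\subset M_2$, and either $y\otimes l\subset M_2$ or $y\in l$ is imposed. The first inclusion forces $h_2=2$ and $\{j_1,i_2\}=\{2,3\}$. It follows that $I$ contains
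$$(1;15),\quad(1;24),\quad(2;14),\quad(2;23),\quad(3;12).$$
These generate all triples of level at most $7$ except $(3;13)$ and $(4;12)$. So only four sets $I$ remain. Moreover, $r\ge3$, and $r=3$ requires $(4;12)\in I$. The value $i_2=2$ requires $(3;13)\in I$ and $(4;12)\notin I$.

In each case we enclose the uncovered pieces in a union $X^\circ$ of pieces, defined by a single orbit of the parabolic subgroup of $\nu$ on a partial flag variety. Ordering these orbits by closure, we see that it suffices to pave $X^\circ$.

Locally choose a basis $\pi,\pi'$ of $\Pi$ with $W_1=\langle\pi+\sigma\rangle$ and $\sigma\in K$. By \eqref{nf}, the form $(a,x')\mapsto\omega_a(\pi+\sigma,x')$ has symmetric part $q$, and its alternating part determines $\sigma$. On $X^\circ\cap\{x\ne y\}$ this form will be $\beta$. Hence $(q,x,y)$ determines $W_1$ there.

\medskip
\emph{First, let $(3;13)\in I$ and $(4;12)\notin I$.} Define $X^\circ$ by
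$$\eta\notin A_3,\qquad W_1\not\subset K,\qquad W_3+K=W.$$
Then $q$, $x=W_3\cap K$, $l=W_4\cap K$, $y$ and $m$ are morphisms on $X^\circ$, and both of its pieces have $M_1=M^*$ and $m\otimes x\subset M_2$. On the closed subset $x\in m$, the point $x$ is therefore a base point. There Lemma~\ref{bruhat} handles positions (0), (1), (2). In position (3), $l$ is the tangent at $x$ and $y\in q\setminus l$, which gives an $\mA^1$-bundle over $\mP^1$ for each base point. So this closed subset is paved.

The rest of $X^\circ$ maps to $\cN^+$. Write $W_3=W_1+x+\langle\pi'+\sigma'\rangle$ with $\sigma'\in K/x$. Condition $(2;23)$ reads
$$Q_{\pi'}(a,x)+\det(a,\sigma',x)=0\qquad(a\in m).$$
It has a unique solution, since $x\notin m$. Then $W_4=W_3+l$. Condition $(3;13)$ determines the complement $A_3$ of $\eta$, and hence $A_1$ and $A_2$. Conditions $(1;15)$ and $(2;14)$ now hold.

It remains to choose $W_2$. Condition $(1;24)$ says that $W_2/W_1$ is killed by the linear form $\tau=\omega_y(\cdot,x')$ on $W_3/W_1$, where $l=\langle x,x'\rangle$. Its value at $x$ is $\det(y,x,x')$. Where this vanishes we may take $x'=y$, and its other value is then $Q_{\pi'}(y,y)$. So the zero scheme of $\tau$ is defined by the two equations ``$y\in l$'' and ``$y$ is a base point''. Away from it, $W_2$ is determined. It meets only three kinds of strata of Lemma~\ref{N}.
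\begin{itemize}
\item In the second stratum of (b), with coordinates $y$, $l\cap\Lambda$ and $x$, it is the reduced line where the first two equal the other base point on $\Lambda$. The preimage is the blow up of a line in $\mA^3$.
\item In the line bundle over $\cZ_2$, it is the zero section, a Cartier divisor. The preimage is a closed copy of the stratum together with an $\mA^1$-bundle over $\cZ_2$.
\item In the line bundle over $\cZ_5$, it is the zero section over the reduced divisor where $y$ is a base point. This divisor consists of three disjoint affine planes. The preimage is the blow up in (P3).
\end{itemize}
Hence $X^\circ$ is paved.

\medskip
\emph{Finally, consider the other three sets $I$.} Define $X^\circ$ by
$$\eta\notin A_2,\qquad W_1\not\subset K,\qquad\dim(W_2\cap K)=1,\qquad\dim(W_4\cap K)=2,$$
and add the condition $\eta\notin A_3$ if $(4;12)\notin I$. Now $x=W_2\cap K$ and $l=W_4\cap K$. On every piece of $X^\circ$ we have $y\in l$, and
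$$M^*\subset M_1\subset M^*+K\otimes l,\qquad M_2\subset m\otimes x.$$
The subset $x=y$ is paved by Lemma~\ref{bruhat}. The rest maps to $\cN''$, which we partition by the transposes of the strata of $\cN'$.

Apart from those over the transpose of $\cZ_3$, each stratum lies in position (3) or in position (2). Over a stratum in position (3), only pieces with $i_2=3$ occur, because for $i_2=4$ condition $(2;23)$ forces $l=m$. These pieces have $M_1=M^*$, and \eqref{cond} imposes nothing more. The strata in position (2) are
$$\{x,y\in\Lambda,\ x\ne y\}\qquad\text{and}\qquad\{x\in\Lambda'\setminus n,\ y\in\Lambda'\setminus x\}.$$
On them \eqref{cond} can only add that $x$ is a base point, or that $y=n$. This leaves affine lines or points. So Lemma~\ref{attract} paves the preimages of all these strata, piece by piece.

The last strata are the affine planes
$$x\in\Lambda\setminus b,\qquad y\in\Lambda'\setminus n,\qquad l=xy,\qquad m=\Lambda'.$$
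Over such a plane $W_1$ and $W_2=W_1+x$ are determined, and every $\omega_a$ vanishes on $W_2$. Write $W_4=W_1+l+\langle\pi'+\sigma'\rangle$ with $\sigma'\in K/l$. Since $x\ne y$, condition $(1;24)$ determines $\sigma'$. Then $(2;14)$ determines the lift $A_2$ of $m$, and hence $A_1$, and $(1;15)$ holds.

Condition $(2;23)$ says that $W_3/W_2$ is killed by the linear form $\omega_a(x,\cdot)$ on $W_4/W_2$, where $a$ spans $A_2/A_1$. This form never vanishes. If it did, we would have $l=m$, so $x=n$, and also $Q_{\pi'}(x,x)=0$; but $n$ is not a base point. So $W_3$ is determined.

If $(3;13)\notin I$, then $A_3$ moves freely in an affine or a projective line. If $(3;13)\in I$, then also $(4;12)\in I$, and $A_3/A_2$ must be killed by the linear form $a\mapsto\omega_a(W_1,W_3)$ on $A/A_2$. This form never vanishes either. If it did, taking $a=\eta$ would give $W_3=W_1+l$. Then $\beta(K,l)=0$, so $l=\Lambda$, contrary to $y\notin\Lambda$. Thus the preimage of the plane is the plane itself, or an $\mA^1$-bundle or a $\mP^1$-bundle over it.

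This paves $X^\circ$ in all cases, and completes the proof of Theorem~\ref{main}.

\end{document}
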